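\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\CH}{\mathbb C\mathcal H}
\newcommand{\ghyp}{g^{\CH}}
\newcommand{\Xbar}{\overline X}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

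\title{Handles without obstructions in ACH Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Biquard and Rollin attached $1$-handles to asymptotically complex hyperbolic Einstein manifolds whose metric is unobstructed. We remove this hypothesis, and we allow Weinstein handles of every index. The resulting metrics are always unobstructed. In particular, every asymptotically complex hyperbolic Einstein metric is a limit, on compact sets, of unobstructed ones.
\end{abstract}
\maketitle

\section{Introduction}
An \emph{asymptotically complex hyperbolic} (ACH) Einstein manifold can be modified by surgery on its boundary at infinity. Biquard and Rollin \cite{BR} did this for $1$-handles, assuming that the linearized Einstein operator has no $L^2$ kernel. We show that this assumption is superfluous, and that all the handles of Weinstein's contact surgery can be used.

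\subsection{Statement of results}
Let $\Xbar$ be a compact manifold of dimension $2n\geq4$ without closed components, with interior $X$ and boundary $Y$. Let $\xi=\ker\eta$ be a contact structure on $Y$, and $J$ a smooth almost complex structure on $\xi$ such that $\gamma=d\eta(\cdot,J\cdot)$ is a metric. The pair $(\eta,J)$ need only be defined up to sign. On a collar $[0,u_0)\times Y$, put
\begin{equation}\label{eq:g0}
g_0=\frac{du^2+\eta^2}{u^2}+\frac\gamma u,\qquad w=\sqrt u .
\end{equation}
A metric $g$ on $X$ is ACH if $g-g_0$ and all its covariant derivatives decay like a fixed positive power of $w$. If $g$ is Einstein, its \emph{obstruction space} is
$$K=\ker_{L^2}L,\qquad L=\nabla^*\nabla-2\mathring R,$$
where $L$ acts on symmetric $2$-tensors. The metric is \emph{unobstructed} if $K=0$.

A \emph{Weinstein handle} of index $m$, with $1\leq m\leq n$, is attached along an isotropic sphere $S^{m-1}\subset Y$. Along the sphere one is given a coorientation of $\xi$ and a trivialization of the conformal symplectic normal bundle. The new boundary is again a contact manifold \cite{Eli,Wei}. For $m=1$ these are exactly the handles allowed in \cite{BR}.

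\begin{theointro}\label{theo:main}
Let $g$ be any ACH Einstein metric on $X$, with contact structure $\xi$ at infinity. Let $(\Xbar{}',\xi')$ be obtained from $(\Xbar,\xi)$ by attaching finitely many Weinstein handles, of arbitrary indices $1\leq m\leq n$.

Then $X'$ carries an unobstructed ACH Einstein metric with contact structure $\xi'$ at infinity. On any given compact subset of $X$, it can be chosen arbitrarily $C^\infty$ close to $g$.
\end{theointro}

The main theorem of \cite{BR} is the case where $g$ is unobstructed and all the indices equal $1$. The number of handles may also be zero:

\begin{corintro}\label{cor:dense}
Every ACH Einstein metric is the $C^\infty_{\rm loc}$ limit of unobstructed ACH Einstein metrics on the same manifold, with the same contact structure at infinity.
\end{corintro}

\begin{rmk}
The construction changes $J$, and we do not claim that the CR structures in Corollary~\ref{cor:dense} converge smoothly. Contact surgery has no handles of index larger than $n$, and we prove nothing about such handles.
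\end{rmk}

\subsection{Applications and earlier work}
The obstruction is known to vanish in the following cases:
\begin{enumerate}
\item negative sectional curvature \cite{Biq00};
\item self-dual metrics, such as those of \cite{CS}, and K\"ahler--Einstein metrics with $H^1_c(X,TX)=0$, see \cite{BR};
\item Cheng--Yau metrics of strictly pseudoconvex domains in Stein manifolds, for $n\geq3$ \cite{Mat}.
\end{enumerate}
With Theorem~\ref{theo:main} no such criterion is needed. For example, any two ACH Einstein manifolds of the same dimension have an ACH Einstein boundary connected sum. By Corollary~\ref{cor:dense} and \cite{Biq00}, if one CR structure on $(Y,\xi)$ bounds an ACH Einstein metric on $X$, then a nonempty open set of them do.

For $n\geq3$ and $\xi$ cooriented, the condition on the handles is topological, by Eliashberg's theorem \cite[Theorem 13.1]{CE}. So one may add to $\Xbar$ any cobordism with handles of index at most $n$ which has an almost complex structure extending that of $\xi$.

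\smallskip
In the real hyperbolic case, Mazzeo and Pacard \cite{MP} compensate for the $L^2$ kernel by varying the conformal infinity to first order, as in Anderson's work \cite{And}. This is insufficient here. A variation of $J$ only detects the term of order $w^{2n}$ in an obstruction, and there are independent terms of higher order. We show that these are detected by the \emph{second} variation, whose sign turns out to be indefinite. Once this is known, wormholes can be glued, and a well chosen wormhole lowers $\dim K$. The wormholes are finally cancelled by $2$-handles. Thus even the result for $1$-handles uses handles of higher index. These are K\"ahler--Einstein, with a shape inspired by \cite{Eli}.

Section~\ref{sec:models} contains the computations on the model spaces. The handles are built in Section~\ref{sec:preglue} and glued in Section~\ref{sec:glue}. The obstruction is removed in Section~\ref{sec:obs}.

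\section{Geometry of the models}\label{sec:models}
Put $E(g)=\Ric^g+\frac{n+1}2g$, with derivatives $E'$ and $E''$. Let $\delta^*$ be the symmetrized covariant derivative, $B=-\dv+\frac12d\tr$, and $P=\nabla^*\nabla+\frac{n+1}2$. When $E(g)=0$,
\begin{equation}\label{eq:ident}
E'=\tfrac12L-\delta^*B,\qquad BE'=0,\qquad BL=PB,\qquad \dv L=P\dv .
\end{equation}
For tensors, $f=O(\varphi)$ means that every covariant derivative of $f$ is bounded by a multiple of $\varphi$. An exponent $a-$ stands for every exponent less than $a$. We write $\cS$ for the bundle of $J$-anti-invariant symmetric forms on $\xi$, and $\hat A=A/u$ for $A\in\cS$.

\subsection{The Siegel domain}
We take
$$\CH^n=\{(z,\zeta)\in\CC^{n-1}\times\CC:\ u=\zeta+\bar\zeta-|z|^2>0\},\qquad \ghyp=4(-\log u)_{i\bar j}.$$
With $2\zeta=u+|z|^2-iv$, this is \eqref{eq:g0} for $\eta=dv+2\Im(\bar z\cdot dz)$ and $\gamma=4|dz|^2$. Put $\rho=|\zeta|^{1/2}$. The dilations multiply $w$ and $\rho$ by the same factor. The inversion $I_\eps(z,\zeta)=(\eps z/\zeta,\eps^2/\zeta)$ is an isometry, with $I_\eps^*\rho=\eps/\rho$ and $I_\eps^*w=\eps w/\rho^2$. For $a>2n$,
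\begin{equation}\label{eq:shell}
\int_{r<\rho<2r}(w/\rho)^a\quad\text{is finite and independent of }r .
\end{equation}

For constant $A\in\cS$ one has $L(w^{2n}\hat A)=0$. Put $h_0=w^{2n}\hat A_0$ and $h_1=I_1^*(w^{2n}\hat A_1)$. Let $\mathcal F(A_0,A_1)$ be the flux through $\{\rho=1\}$ of the divergence free field $\ip{\nabla h_1,h_0}-\ip{h_1,\nabla h_0}$.

\begin{lemma}\label{lem:flux}
If $A_0,A_1\neq0$, then $\mathcal F(A_0,R^*A_1)\neq0$ for some $R\in U(n-1)$.
\end{lemma}
\begin{proof}
The form $\mathcal F$ is $U(n-1)$-invariant and $\cS$ is irreducible, so it suffices to show $\mathcal F\neq0$. The field is $O((w/\rho)^{4n})$, so its flux may be computed through a horosphere. By homogeneity, $\int_{u=c}\ip{h_1,\hat A_0}\,dz\,dv$ is independent of $c$, and the flux is therefore a nonzero multiple of it. For $A_0=d\bar z_1^2$ and $A_1=dz_1^2$ this integral is proportional to
$$\int_{u=1}|\zeta|^{2-2n}\zeta^{-4}(\zeta-|z_1|^2)^2\,dz\,dv .$$
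Expand the square, use $\int\zeta^{-a}\bar\zeta^{-b}\,d\Im\zeta=2\pi\frac{\Gamma(a+b-1)}{\Gamma(a)\Gamma(b)}(2\Re\zeta)^{1-a-b}$, and integrate in $z$. The result is a positive multiple of $\frac1{n!}-\frac2{(n+1)!}+\frac2{(n+2)!}>0$.
\end{proof}

\subsection{Invariant deformations}
Consider the Heisenberg invariant metrics
\begin{equation}\label{eq:diag}
dt^2+a(t)^2\eta^2+4\sum b_j(t)^2|dz_j|^2,\qquad H=\Big(\log a\prod b_j^2\Big)' .
\end{equation}
For $\ghyp$ one has $t=-\log u$ and $a=b_j^2=e^t$. The Ricci eigenvalues are $-a''/a-2\sum b_j''/b_j$ and
$$-(\log a)''-H(\log a)'+\sum\frac{a^2}{2b_j^4},\qquad -(\log b_j)''-H(\log b_j)'-\frac{a^2}{2b_j^4}.$$

\begin{lemma}\label{lem:modes}
Let $h\neq0$ be a Heisenberg invariant solution of $E'h=0$ on $\CH^n$, with $h(\partial_u,\cdot)=0$. Suppose that its orthonormal components are $w^\sigma$ times polynomials in $\log w$, with $\sigma>2n$. Then there are no logarithms, and one of the following holds:
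\begin{enumerate}
\item[(i)] $n\geq3$, $\sigma=n+\sqrt{n^2+8}$, and $h$ is a trace free Hermitian form on $\xi$;
\item[(ii)] $\sigma=2n+2$, and $h$ is $U(n-1)$-invariant and unique up to scale.
\end{enumerate}
\end{lemma}
\begin{proof}
Split $h$ into its four $U(n-1)$-types. The part in $\cS$ satisfies $f''+nf'=0$, so has order $0$ or $2n$. For the part mixing $\eta$ and $\xi$, the Codazzi equation says that the orthogonal complement of $\partial_v$ is independent of $t$, so the order is $-1$. Both parts vanish.

The remaining parts are tangent to \eqref{eq:diag}. Let $\alpha,\beta_j$ be the variations of $\log a,\log b_j$. If $\alpha=\sum\beta_j=0$, then $\beta_j''+n\beta_j'=2\beta_j$, which gives (i). If all $\beta_j$ equal $\beta$, then $f=\alpha-2\beta$ satisfies $f''+nf'=(n+1)f$. When $f=0$, the equations become $\beta''+2n\beta'=0=n\beta''+(n+1)\beta'$, so $\beta'=0$. This gives (ii).
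\end{proof}

\subsection{The second variation}
On an Einstein manifold, let $k$ be a bounded solution of $E'k=0$, and put
$$q_h(k)=\int\ip{E''(k,k),h^\dagger},\qquad h^\dagger=h-\tfrac12(\tr h)g .$$
The Bianchi identity gives $BE''(k,k)=0$. So $q_h$ is unchanged when $\delta^*\alpha$ is added to $h$, provided the integrals converge absolutely.

A \emph{test solution} is a solution of $E'k=0$ on $\CH^n$ such that $k=e^{-u}\hat A+O(w(1+\rho)^{-\infty})$, where $A$ is a Schwartz section of $\cS$.

\begin{prop}\label{prop:indef}
For $h$ as in Lemma~\ref{lem:modes}, the form $q_h$ is positive definite on spaces of test solutions of arbitrarily large dimension.
\end{prop}
\begin{proof}
Up to sign, $q_h(k)$ is the third variation of the Einstein--Hilbert action in the directions $h,k,k$. By symmetry of the third variation,
\begin{equation}\label{eq:third}
q_h(k)=\int\frac d{ds}\Big|_{s=0}\big(\ip{E'_{g_s}k_s,k_s^\dagger}_{g_s}\,\mathrm{vol}_{g_s}\big),
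\end{equation}
where $g_s$ is tangent to $h$ and $k_s=k$. Since $E'k=0$, we may also take $k_s=k+s\dot k$, with $\dot k$ bilinear in $h$ and $k$.

We shall exhibit complex solutions proportional to $e^{i\lambda v}$, for which \eqref{eq:third}, integrated in $(u,z)$ only, takes either sign. Superpose the dilates of such a solution with an amplitude in $C_c^\infty(0,\infty)$, and take the real part. This gives test solutions, and the proposition follows from Plancherel's formula in $v$. In case (ii) we may use any invariant solution of order $2n+2$, since it is a multiple of $h$ modulo some $\delta^*\alpha$ of that order.

\emph{The case $n\geq3$.} For an Einstein metric \eqref{eq:diag}, put
$$\theta=b_1dz_1,\qquad f=\phi(t)\,\bar z_2^{\,\ell}e^{iv-|z|^2}.$$
The tensor $\theta^2$ is trace free and divergence free. It is a Lie derivative of the metric along a linear symplectic field, so $L\theta^2=0$. As $\theta(\nabla f)=0$, the tensor $f\theta^2$ is also divergence free. Only the $\partial_v$ component of $\nabla f$ contributes to $\nabla_{\nabla f}\theta$, and $\nabla_{\partial_v}\theta=-i\frac{a^2}{2b_1^2}\theta$. Hence $L=2E'$ acts on $f\theta^2$ by
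\begin{equation}\label{eq:ode}
\phi\longmapsto-\phi''-H\phi'+\Big(a^{-2}+\sum b_j^{-2}+2\ell b_2^{-2}-2b_1^{-2}\Big)\phi .
\end{equation}
This formula holds to first order along a family which is Einstein to first order. On $\CH^n$ the equation is $u\phi_{uu}-(n-1)\phi_u=(u+n-3+2\ell)\phi$. For $\ell=0$ and $\ell=2$ it has the solutions
$$\phi_0=(n-1+2u)e^{-u},\qquad \phi_2=\int_1^\infty e^{-ur}(r+1)^{-n-1}dr .$$

In case (i) take $\ell=0$. The variation of \eqref{eq:ode} is multiplication by $4u\beta_1$. Since $\sum\beta_j=0$, both signs occur after permuting the coordinates.

In case (ii) use the Einstein metrics $dx^2/F+F\eta^2+x\gamma$, where $x=1/u$ and $F=x^2+sx^{1-n}$. The volume density is $x^{n-1}dx$, and \eqref{eq:third} is a positive multiple of
$$\int(\phi_x^2-x^{-4}\phi^2)\,dx=\int u^2(\phi_u^2-\phi^2)\,du .$$
The integrand is negative for $\phi_0$ and positive for $\phi_2$.

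\emph{The case $n=2$.} Use the K\"ahler variation $h=4(u^3)_{i\bar j}$. Its eigenvalues are $-3u^3$ on $\xi$ and $6u^3$ on $\xi^\perp$, so it solves the linearized Monge--Amp\`ere equation. Put
$$\kappa_1=\frac{e^{-\zeta}}u(1+u)\,dz^2,\qquad \kappa_2=\frac{e^{-\zeta}}u\big(\bar z\,dz^2+2(1+u)\,dz\,d\zeta\big).$$
The inverse metric is proportional to $u^2\partial_\zeta\partial_{\bar\zeta}+uZ\bar Z$, with $Z=\partial_z+\bar z\partial_\zeta$. Contracting $\bar\partial\kappa_i$ with it gives $\dv\kappa_i=0$. The Christoffel symbols are $-(u_i\delta_j^l+u_j\delta_i^l)/u$, so $\partial^\nabla\kappa=u^{-1}\partial(u\kappa)$. Thus
$$\partial^\nabla\kappa_i=-e^{-\zeta}d\zeta\wedge dz\otimes\sigma_i,\qquad \sigma_1=dz,\quad\sigma_2=d\zeta=\partial u+\bar z\,dz .$$
These sections are holomorphic.

On a K\"ahler--Einstein manifold, an anti-invariant symmetric tensor is a $T^{1,0}$-valued $(0,1)$-form $\mu$, and $L$ is a positive multiple of $\bar\partial^*\bar\partial+\bar\partial\bar\partial^*$ \cite[pp.~362--363]{Bes}. For $\kappa_i$ we have just shown $\bar\partial^*\mu=0$ and $\bar\partial^*\bar\partial\mu=0$. So $E'\kappa_i=0$.

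Let $\mu_s$ be the $g_s$-symmetrization of $\mu$. Then \eqref{eq:third} is proportional to the derivative of $\|\bar\partial\mu_s\|^2+\|\bar\partial^*\mu_s\|^2$. By the two equations for $\mu$, only the variation of the norm in the first term contributes. For $n=2$ this norm depends only on the metric on the factor $T^{1,0}$. Now $|\partial u|^2$ and $|dz|^2$ are proportional to $u^2$ and $u$. Up to positive factors, we obtain
$$-\int u^4e^{-u-|z|^2}<0\qquad\text{and}\qquad\int u^3(2u^2-u|z|^2)e^{-u-|z|^2}=\pi(2\cdot5!-4!)>0$$
for $\kappa_1$ and $\kappa_2$ respectively.
\end{proof}

\subsection{Tubes}
Let $\Theta$ be $\frac{n+1}2$ minus the largest eigenvalue of $\mathring R$. An Einstein manifold will be called \emph{admissible} if $\Theta>0$ almost everywhere.

For a positive function $U$ on a domain of $\CC^m$, put
$$g[U]=4(-\log U)_{i\bar j},\qquad \cJ(U)=U^{m+1}\det(-\log U)_{i\bar j}.$$
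Let $Q_{i\bar jp\bar q}$ be the curvature in a unitary frame, with sign and scale such that $Q=Q^0=\delta_{ij}\delta_{pq}+\delta_{iq}\delta_{pj}$ for the ball. Put $W=Q-Q^0$. Then $\mathring R=\frac12Q$ on symmetric $(2,0)$-tensors, and $\mathring R=-\frac12Q$ on Hermitian tensors. In particular $\CH^n$ is admissible.

\begin{lemma}\label{lem:hartogs}
For $z''\in\CC^{n-m}$, put $\hat U=U-|z''|^2$. On $\{\hat U>0\}$ one has $\cJ(\hat U)=\cJ(U)$, and the tensor $W$ of $g[\hat U]$ is $t=\hat U/U$ times that of $g[U]$, extended by zero. Bounds on the geometry of $g[U]$ give bounds on that of $g[\hat U]$.
\end{lemma}
\begin{proof}
Multiply $U$ by $|e^f|^2$ and $z''$ by $e^f$, with $f$ holomorphic, and choose normal coordinates. Then $U=1-|z|^2+U_{2,2}+O(|z|^5)$, where $U_{2,2}$ has bidegree $(2,2)$. Near $(0,z'')$, the potential $-\log\hat U$ is that of the ball minus $U_{2,2}/t$, up to order five. The metric in the $z$ directions is multiplied by $1/t$. This gives both formulas. An automorphism of the ball sending $(0,z'')$ to $0$ rescales $z$ by $t^{-1/2}$ and $\hat U$ by $t^{-1}$, and so provides uniform charts.
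\end{proof}

For $m\geq2$ and $0\leq b\leq1$, let
$$M_b=\{z\in\CC^m:|\Im z|<1+b\Re z_m\}.$$
This convex domain contains no complex line, so it has a unique complete metric $g[U]$ with $\cJ(U)=1$ \cite{CY,MY}. Squaring $1+z_m$ identifies $M_1$ with the ball. As in Bland's study of another family of domains \cite{Bla}, the curvature is governed by an ordinary differential equation.

\begin{prop}\label{prop:tubes}
On $M_b\setminus\RR^m$ one has $W<m-1$ on symmetric $(2,0)$-tensors and $W>-m$ on Hermitian tensors.
\end{prop}
Thus $M_b$ is admissible if $m=n$. If $m<n$, a K\"ahler--Einstein manifold whose tensor $W$ is pointwise $t$ times that of $M_b$, with $0\leq t\leq1$, is admissible.

\begin{proof}
The letters in this proof are not used elsewhere with the same meaning. We may assume $b<1$. Put $l=m-1$.

If $b>0$, translate $z_m$ and rescale the other coordinates. Then $M_b=\{s<2\arctan b\}$, where $\sin(s/2)=|\Im z|/|z_m|$ and $\Re z_m>0$. This is a Grauert tube over real hyperbolic space, whose isometries act transitively on the level sets of $s$ (compare \cite{Kan}). Put $S=\sin s$ and $\varkappa=1$. If $b=0$, put $S=s=2|\Im z|$ and $\varkappa=0$. The metric has an even potential $\varphi(s)$. With $x=\varphi'$ and $p=\varphi''$, the equation is $p(x/S)^l=e^{(m+1)\varphi}$. Put
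$$X=\frac px,\qquad Y=\frac1S,\qquad T=\frac{S'}S,\qquad \Pi=\frac{p'}p=(m+1)x-l(X-T).$$
Then $Y^2-T^2=\varkappa$. Moreover $p(0)>\varkappa$. For $b>0$ this follows by comparison with the ball $\{s<\pi/2\}$, where $\varphi=-\log\cos s$, and the strong maximum principle.

Use the index $0$ for the radial direction and $i,j,p,q$ for the others. By $O(l)$-invariance and complex conjugation, the curvature has real components
\begin{gather*}
Q_{0\bar00\bar0}=\mathsf A,\qquad Q_{0\bar0i\bar j}=\mathsf B\delta_{ij},\qquad Q_{0\bar i0\bar j}=\mathsf E\delta_{ij},\\
Q_{i\bar jp\bar q}=\mathsf C(\delta_{ij}\delta_{pq}+\delta_{iq}\delta_{pj})+\mathsf D\delta_{ip}\delta_{jq},
\end{gather*}
with $\mathsf A+l\mathsf B=\mathsf B+m\mathsf C+\mathsf D=m+1$. Complexified geodesics are totally geodesic, so $p\mathsf A=\Pi'$. The fibers of the tube are also totally geodesic, with metric $p\,ds^2+2x(Y+T)^{-1}g_{S^l}$. Their radial and tangential curvatures are $\frac14(\mathsf E-\mathsf B)$ and $\frac14(\mathsf D-\mathsf C)$. These relations give
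$$p\mathsf B=(X-T)',\qquad \mathsf C=\frac{X-T}x,\qquad p\mathsf D=XT-Y^2,\qquad \mathsf E=(m+1)(1-\mathsf C)\frac YX .$$
If $l=1$, only $2\mathsf C+\mathsf D$ is defined, and we take these formulas as definitions. Note that $p(\mathsf C-\mathsf D)=(X-T)^2+\varkappa\geq0$.

The functions $F=1-\mathsf C$ and $G=p\mathsf D$ satisfy
$$F'=G/x-(m+1)XF,\qquad G'=\big(x(1+mF)-T\big)G+(m+1)xY^2F .$$
At $s=0$ we get $\mathsf D=(m+1)F$ and $(m+2)F=1-\varkappa/p(0)>0$. The off-diagonal coefficients of the system are positive, so $F$ and $G$ stay positive. Hence $X>Y\geq T>0$, $0<\mathsf D\leq\mathsf C<1$ and $\mathsf E>0$ for $s>0$. Since $\Pi-X+Y\geq x(m+1-m\mathsf C)>0$, we also have
$$p(\mathsf B-\mathsf E)=(X-Y)(\Pi-X+Y)+2Y(Y-T)>0 .$$
Next, $\mathsf D\leq\mathsf C$ gives $F'\leq X(1-(m+2)F)$, so $F\leq\frac1{m+2}$. Therefore
$$\mathsf B=1+mF-\mathsf D<\frac{2(m+1)}{m+2}.$$

On symmetric tensors, $m+1-Q$ has the positive eigenvalues $m+1-2\mathsf B$ and $m+1-2\mathsf C$, and the block
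$$\begin{pmatrix}l\mathsf B&-\sqrt l\,\mathsf E\\-\sqrt l\,\mathsf E&\mathsf B+(l-1)(\mathsf C-\mathsf D)\end{pmatrix},$$
which is positive because $\mathsf B>\mathsf E>0$. Here $W=Q-2$. On trace free Hermitian tensors, $Q=W+1$ has the eigenvalues $\mathsf B\pm\mathsf E\geq0$, $\mathsf C\pm\mathsf D\geq0$ and $\mathsf A-\mathsf B>1-m$. Finally $W$ kills the metric.
\end{proof}

\section{Pregluing}\label{sec:preglue}
\subsection{Deformations of ACH metrics}\label{sec:def}
Let $g$ be ACH Einstein, and let $C_a$ be the space of tensors which are $O(w^a)$. In Banach space arguments we use H\"older completions of high order; solutions are smooth by elliptic regularity. We fix a small $\delta>0$ with $g-g_0\in C_{2\delta}$, and decrease it when necessary. We use three known results.
\begin{enumerate}
\item[(F1)] For $0<a<2n$, the operator $L$ on $C_a$ has kernel $K$ and range $K^\perp$. The space $K$ is finite dimensional and consists of trace free, divergence free tensors. The indicial operator of $L$ is $-\frac14w\partial_w(w\partial_w-2n)+\mathcal A$, where $\mathcal A\geq0$ is symmetric with kernel $\cS$. See \cite[I.3, I.4]{Biq00} and \cite[\S1]{Mat}.
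\item[(F2)] Put $\Phi^{g_1}(g_2)=E(g_2)+\delta^*_{g_2}B_{g_1}g_2$. If this vanishes, $\Ric^{g_2}<0$, and $B_{g_1}g_2\to0$ at infinity, then $E(g_2)=0$ and $B_{g_1}g_2=0$ \cite[I.1.4]{Biq00}.
\item[(F3)] After pullback by $\exp\alpha$, where $\alpha$ is supported near infinity and decays like a power of $w$, the metric $g$ is polyhomogeneous. That is, it has an expansion in terms $w^\sigma(\log w)^j$ with smooth coefficients on $Y$ \cite{BH}.
\end{enumerate}

\begin{lemma}\label{lem:exp}
Let $h\in C_\delta$. Suppose that $Lh=0$, or that $Lh$ is a natural quadratic differential expression in an element of $K$. Then $h=w^{2n}\hat\tau_h+O(w^{2n+\delta})$ for a smooth section $\tau_h$ of $\cS$. In the gauge \textup{(F3)}, $h$ is polyhomogeneous.
\end{lemma}
\begin{proof}
The first assertion is unaffected by the change of gauge, so assume that $g$ is polyhomogeneous. Treat $Lh=0$ first. By (F1), $h\in C_{2n-}$. A contact vector field $Z$, extended to the collar, is $O(w^{-2})$, and iterated Lie derivatives of $g$ along such fields are $O(1)$. Thus $\mathcal L_Zh\in C_{(2n-2)-}$ and $L\mathcal L_Zh\in C_{2n-}$. By (F1), $\mathcal L_Zh\in C_{2n-}$, and we can iterate. Contact fields span $TY$, so all tangential derivatives of the components of $h$ are $O(w^{2n-})$.

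On such tensors, $L$ differs from its indicial operator by terms which gain a power of $w$. Repeated integration in $w$ gives the expansion, and (F1) identifies its first term. In the second case $Lh$ is now polyhomogeneous of order $4n$, and the same argument applies.
\end{proof}

Let $\cV$ be the space of \emph{variations} $k=\chi\hat A+\nu$, where $A$ is a smooth section of $\cS$, $\chi$ is a cutoff on the collar, and $\nu\in C_\delta$. Put $\cN=\{k\in\cV:E'k=0\}$. For $h$ as in the lemma and divergence free, Green's formula gives
\begin{equation}\label{eq:green}
\int_X\ip{E'k,h}=\frac12\int_X\ip{k,Lh}+c_n\int_Y\ip{A,\tau_h},\qquad c_n\neq0 .
\end{equation}
So the annihilator of $E'\cV$ in $K$ is
$$K_1=\{h\in K:\tau_h=0\}=K\cap L^1 .$$
We call $g$ \emph{regular} if $K_1=0$. Choose a subspace $\cV_0\subset\cV$ which \eqref{eq:green} puts in duality with $K/K_1$. It can be supported away from any given submanifold of $Y$ of positive codimension.

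For small $k\in\cV$, the metric $g_k=g+\chi(\gamma e^A-\gamma)/u+\nu$ is ACH. The map
$$\Psi(k,\nu')=\Phi^{g_k}(g_k+\nu')\in C_\delta$$
is smooth, for $\nu'\in C_\delta$ and $k$ in a finite dimensional space. Its differential at $0$ is $E'k+\frac12L\nu'$.

\emph{At a small zero of $\Psi$ where $d\Psi$ is onto, the Einstein metric is regular.} Indeed, by (F2) the range of $d\Psi$ then consists of tensors $E'k+\delta^*\alpha$ with $k$ and $\alpha$ bounded. These are orthogonal to all integrable obstructions.

\subsection{Standardisation along an isotropic submanifold}
Let $\Lambda\subset Y$ be a finite set or a framed isotropic sphere. A neighborhood of $\Lambda$ is modelled on $\RR_v\times T^*\Lambda\times\CC^{n-m}$. Let $\rho^4=v^2+(u+\varrho)^2$, where $\varrho$ is a squared fiber norm in the last two factors. For a point we use the equivalent function $\rho$ of the Siegel domain. Then $w\leq C\rho$ and $d\log\rho=O(w/\rho)$. The next lemma adapts \cite[\S3.3]{BR}.

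\begin{lemma}\label{lem:std}
Let $g$ be regular. Let $g_*$ be an ACH Einstein metric defined near $\Lambda$, with the same $u$ and $\eta$, whose CR structure equals $J$ along $\Lambda$. For small $r$ there are regular ACH Einstein metrics $g^r=g+O(r^\delta)$ such that $g^r-g_*=O(r^\delta w^\delta)$ on $\{\rho<r\}$. For fixed $r$, one has $g^r-g_*=O(w^{2n-})$ on $\{\rho<r/2\}$.
\end{lemma}
\begin{proof}
Write $\gamma_*=\gamma e^A$, so that $|A|\leq C\rho$. Let $\chi_r=\chi(\rho/r)$ equal $1$ for $\rho\leq r$ and $0$ for $\rho\geq2r$. Form \eqref{eq:g0} with $\gamma e^{\chi_rA}$, and add the remainders of $g_*$ and $g$ with weights $\chi_r$ and $1-\chi_r$. The resulting metric $\tilde g$ is $g+O(r^{2\delta})$. The derivatives of the components of $\chi_rA$ along an orthonormal frame are $O(w)$, uniformly in $r$. So $E(\tilde g)=O(w^{2\delta})$. It is supported in $\{\rho\leq2r\}$, hence is $O(r^\delta w^\delta)$.

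Take $\cV_0$ supported away from $\Lambda$, and replace $g_k$ by $g_k+\tilde g-g$ in $\Psi$. The implicit function theorem gives a zero of size $O(r^\delta)$ at which the differential is onto. This defines $g^r$.

On $\{\rho<r\}$, the tensor $\nu=g^r-g_*$ solves $\Phi^{g_*}(g_*+\nu)=0$. If $\nu=O(w^a)$ and $\chi$ is a cutoff smooth on $\Xbar$, then $L_{g^r}(\chi\nu)=O(w^{2a}+w^{a+1})$. By (F1), any exponent below $2n$ is reached in finitely many steps.
\end{proof}

\subsection{The K\"ahler--Einstein handle}
Let $2\leq m\leq n$, and identify the attaching sphere $\Lambda$ with the unit sphere of $\RR^m$. Rescale $\eta$ so that $\gamma|_{T\Lambda}$ has the round volume form. Write the points of $\CC^m$ near $\Lambda$ as $e^\zeta\theta$, where $\zeta=x+iy$ and $\theta$ lies in the quadric $\sum\theta_i^2=1$. On the quadric, near $\Lambda$, choose a conjugation invariant function
$$\varrho=\gamma(\Im\theta,\Im\theta)+O(|\Im\theta|^3).$$
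It is strictly plurisubharmonic. With $\omega=\zeta^2$ and $\tilde z\in\CC^{n-m}$, put
$$\hat D=\{(\theta,\omega,\tilde z):\Re\omega>\varrho+\beta(|\omega|^2)+|\tilde z|^2\}.$$
Here $\beta$ is convex, vanishes near $0$, and then grows so fast that $\hat D$ is a small bounded domain. It is smooth and strictly pseudoconvex. Let $g_D$ be its Cheng--Yau metric, which is ACH. On $\hat D$ we take $x=\Re\sqrt\omega>0$. The sets $\{x<r\}$ shrink to $\Lambda$, and $d\log x=O(1)$ by the Schwarz lemma.

Along $\Lambda\subset\partial\hat D$ the contact distribution is $(T\Lambda\otimes\CC)\oplus\CC^{n-m}$. Make the given framing unitary. It then identifies this Hermitian bundle with $\xi|_\Lambda$. The isotropic neighborhood theorem \cite[2.5.8]{Gei} gives a contactomorphism which induces this identification on $T\Lambda$ and on the symplectic normal bundle. The remaining unipotent discrepancy is removed by a contact Hamiltonian vanishing to second order on $\Lambda$. So $g_D$ can serve as $g_*$ in Lemma~\ref{lem:std}.

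\begin{prop}\label{prop:handle}
There are smooth bounded strictly pseudoconvex domains $\hat\Omega_j\subset\CC^n$, identified with $\hat D$ on $\{x>2j^{-1/2}\}$, whose Cheng--Yau metrics $g_j$ have the following properties.
\begin{enumerate}
\item[(a)] Their geometry is uniformly bounded. Their pointed limits, along sequences with $\limsup x\leq0$, are admissible.
\item[(b)] For each $r>0$, $g_j-g_D\to0$ in $C_{n+1}$ on $\{x\geq r\}$.
\item[(c)] For $r$ small and $j$ large, replacing $\{x<r\}\subset X$ by $\{x<r\}\subset\hat\Omega_j$ is the Weinstein handle attachment along $\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{The shape.} Extend $x$ by negative values inside the unit ball of $\RR^m$. Extend $\varrho+y^2$ to a conjugation invariant function $\mathsf r^2$ near this ball, vanishing on $\RR^m$ with positive normal Hessian. Choose convex functions $\phi=\phi_j(x)>0$, constant for $x\leq-1/j$ and equal to $x$ for $x\geq1/j$, such that
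$$\phi^{i-1}\phi^{(i)}\to0\quad\text{uniformly, for each }i\geq2 .$$
To get them, solve $dx=\phi\,d\tau$ and $d\log\phi=\chi(\tau/j)\,d\tau$, where $\chi$ is a smooth step from $0$ to $1$; then translate and shrink the graph. Put $\Omega_j=\{\mathsf r^2+\beta<\phi^2\}\subset\CC^m$, with $\beta=0$ for $x\leq0$, and
$$U_j^0=c_0\,(\phi^2+\phi'^2y^2)^{-1/(m+1)}(\phi^2-\mathsf r^2-\beta).$$

Take points of $\Omega_j$ at which $\phi\to0$. Rescale by $1/\phi$ about a nearby real point, and make the Hessian of $\mathsf r^2$ Euclidean by a real linear change. Along a subsequence $\phi'\to b$ and $\Omega_j\to M_b$. After normalization, $U_j^0$ converges smoothly, up to the boundary near these points, to
$$|1+bz_m|^{-2/(m+1)}\big((1+b\Re z_m)^2-|\Im z|^2\big).$$
Minus the logarithm of this function is strictly plurisubharmonic and defines a complete metric. The boundary is strictly pseudoconvex where $1+b\Re z_m>0$. Where $\phi$ stays bounded below, the data do not depend on $j$. It follows that for large $j$ the metrics $g[U_j^0]$ are complete with uniformly bounded geometry, and that $\log\cJ(U_j^0)=O(1)$ uniformly \cite[\S1]{CY}. The pointed limits with $\phi\to0$ live on $M_b$, or on the ball if the rescaled points approach the boundary. If $x\to0$ and $jx\to\infty$, then $b=1$ and $\cJ(U_j^0)$ tends to a constant. By the choice of $\eta$, this constant is the same at all points of $\Lambda$. We choose $c_0$ so that it is $1$.

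\emph{The metric.} We use \cite[Theorem 4.4]{CY} in the following form. If $g[U]$ is complete with bounded geometry and $\log\cJ(U)=O(1)$, there is a unique $\psi=O(1)$ such that $\cJ(e^{-\psi}U)=1$ and $g[e^{-\psi}U]$ is equivalent to $g[U]$. The estimates depend only on the bounds for the data. By uniqueness, $\psi$ passes to pointed limits.

Let $\psi_j$ be the solution for $U_j^0$. Then $\psi_j\to0$ where $x\to0$ and $jx\to\infty$. For fixed $j$, the difference $\psi_j-\frac1{m+1}\log\cJ(U_j^0)$ tends to $0$ at the boundary, with all covariant derivatives. So there is $\tilde\psi_j\in C^\infty(\overline\Omega_j)$ within $1/j$ of $\psi_j$ in the $C^j$ norm of $g[U_j^0]$. Let $\chi_j$ be a fixed cutoff of $j^{1/2}x$, equal to $1$ for $x\leq j^{-1/2}$ and $0$ for $x\geq2j^{-1/2}$. Put
$$U_j=e^{-\chi_j\tilde\psi_j}U_j^0,\qquad\hat\Omega_j=\{|z''|^2<U_j\}.$$
The substitution $\tilde z=c_0^{-1/2}\zeta^{1/(m+1)}z''$ identifies $\hat\Omega_j$ with $\hat D$ on $\{x>2j^{-1/2}\}$. Wherever $\phi\to0$, we have $\cJ(U_j)\to1$, and $g[U_j]$ subconverges to the Einstein metric of some $M_b$. Apply the theorem again to $U_j-|z''|^2$. The new correction tends to $0$ at these points, so Lemma~\ref{lem:hartogs} and Proposition~\ref{prop:tubes} give (a).

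\emph{Proof of (b).} On $\{x>2j^{-1/2}\}$, the potentials of $g_j$ and $g_D$ solve the same equation, and their difference $\psi$ is uniformly $O(1)$. The distance from $\{x\geq r/2\}$ to the complement of this set tends to infinity. By uniqueness on pointed limits, $\psi\to0$ in $C_0$ on $\{x\geq r/2\}$. There $\psi$ is killed by a linear operator whose coefficients converge uniformly to those of $\nabla^*\nabla+n+1$. The latter is invertible on $C_a(\hat D)$ for $-2<a<2n+2$. A cutoff smooth up to the boundary has commutator $O(w)$ with these operators. So we gain one power of $w$ at each of $n+1$ steps.

\emph{Proof of (c).} Deform $\log U_j$ linearly to $\log U_j^0$, and then deform the exponent $-1/(m+1)$ to $0$. The boundaries stay strictly pseudoconvex. On $\{x>2j^{-1/2}\}$ they change only by a holomorphic rescaling of $z''$. By Gray's theorem we may thus take the handle to be $\{U>0\}$, with $U=\phi^2-\mathsf r^2-|\tilde z|^2$.

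The function $-\log U$ is strictly plurisubharmonic, and its critical set is the real ball $\{\phi'=0\}$. Perturb $\phi$ slightly, so that on $\RR^m$ it has a single critical point, a nondegenerate minimum. Then $-\log U$ has one critical point, of index $m$. By symmetry its stable disc is real. For $j^{-2}<c\ll r^2$, the level $\{U=c\}$ is a translate of $\partial\hat D$ in $\omega$, and the disc meets it along $\Lambda$, with the framing $\tilde z$. Near $x=r$, the Liouville flow identifies the region between this level and the boundary with a piece of symplectization. So this region extends trivially over the rest of $Y$, as the elementary Weinstein cobordism with attaching sphere $\Lambda$.
\end{proof}

\section{Gluing}\label{sec:glue}
\subsection{Linear theory}
\begin{lemma}\label{lem:gap}
Let $(X,g)$ be ACH Einstein. Let $(X_j,g_j)$ be complete, with uniformly bounded geometry and $\sup|E(g_j)|\to0$. Suppose that $X_j$ contains larger and larger compact subsets of $X$, on which $g_j\to g$. Suppose also that all pointed limits along sequences leaving the compact subsets of $X$ are admissible.

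Then there is $c>0$ such that, for large $j$, the spectral subspace of $L_j=L_{g_j}$ for $[-c,c]$ has dimension at most $\dim K$. In particular $\dim\ker_{L^2}L_j\leq\dim K$, and in case of equality
\begin{equation}\label{eq:gap}
|\ip{L_jf,f}_{L^2}|\leq c^{-1}\|L_jf\|_{L^2}^2 .
\end{equation}
\end{lemma}
\begin{proof}
We have $\ip{L_jk,k}\geq\|\nabla k\|^2-C_1\|k\|^2$. Koiso's formula \cite[12.69]{Bes} gives $\ip{L_jk,k}\geq\int(\Theta_j-o(1))|k|^2$.

Given $N$, there are $M$ and a compact set $Z\subset X$ such that, for large $j$,
$$N\int f^2\leq\int|df|^2+M\Theta_j^+f^2$$
on every unit ball of $X_j$ centered outside $Z$. Otherwise, Rellich's theorem would give a nonzero function on a ball in an admissible manifold with $\int\Theta f^2=0$. Enlarge $Z$ so that $\Theta_j\geq-1/M$ outside it. Sum the inequality for $f=|k|$ over a cover of bounded multiplicity. For $N$ large we get
$$(1+M)\ip{L_jk,k}\geq\|k\|^2\quad\text{for $k$ supported outside }Z .$$

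Let $\chi\in C_c^\infty(X)$ be nonnegative, equal to $1$ near $Z$, and nonzero on each component. If the lemma fails, there are unit vectors $k_j\perp\chi K$ with $L_jk_j\to0$. Their local limit lies in $K$ and is orthogonal to $\chi K$, so it vanishes by analyticity. Then $(1-\chi)k_j$ contradicts the last inequality.
\end{proof}

\subsection{Handles of index at least two}
\begin{theo}\label{theo:glue}
Theorem~\ref{theo:main} holds for an unobstructed metric and one handle of index $m\geq2$.
\end{theo}
\begin{proof}
By Lemma~\ref{lem:std} we may assume $g=g_D+\kappa$ near $\Lambda$, with $\kappa=O(w^{n+1})$; the metric remains unobstructed. Let $\chi(x/r)$ vanish for $x\leq r$ and equal $1$ for $x\geq2r$. Glue $g_j$ to $g$ by
$$g^\sharp=g_D+\chi\kappa+(1-\chi)(g_j-g_D).$$
This is an ACH metric on $X'$. Fix a large integer $s$. Since $w^{n+1}\in L^2$, the $H^s$ norm of $\kappa$ on $\{x\leq2r\}$ tends to $0$ with $r$. If $r\to0$ slowly as $j\to\infty$, Proposition~\ref{prop:handle}(b) gives $E(g^\sharp)\to0$ in $H^s$.

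By Proposition~\ref{prop:handle}(a) and Lemma~\ref{lem:gap}, the operator $L:H^{s+2}\to H^s$ has a uniformly bounded inverse. For each $j$, both facts persist in $w^\eps H^s$ if $\eps=\eps_j>0$ is small enough. Bounded geometry gives uniform quadratic estimates. The contraction principle then solves $\Phi^{g^\sharp}(g^\sharp+\nu)=0$, with $\nu\to0$ in $w^\eps H^{s+2}$. By Sobolev embedding and elliptic regularity, $\nu\in C_\eps$. So $g^\sharp+\nu$ is ACH. It is Einstein by (F2), and unobstructed by Lemma~\ref{lem:gap}.
\end{proof}

\subsection{Wormholes}
We need the Klein construction of \cite{BR} for regular metrics, with a sharp estimate. Suppose that $g$ is regular, and that $g=\ghyp+\kappa$ with $\kappa=O(w^{2n-})$ in two disjoint Siegel charts $\{\rho<3\}$, centered at $p_0,p_1\in Y$. Shrinking the charts, we may assume that $\cV_0$ is supported outside them. Put $\rho=3$ outside the charts.

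Let $X_\eps=\{\rho\geq\sqrt\eps\}$. Identifying its two boundary hypersurfaces by $I_\eps$ gives a manifold $X^\sharp$, which is $X$ with a $1$-handle attached. For a tensor $f$ on $X$, put $f'=\chi(\rho)I_\eps^*f$, where $I_\eps$ exchanges the two charts, and $\chi=1$ for $\rho\leq1$, $\chi=0$ for $\rho\geq2$. Then $g+\kappa'$ and $f+f'$ are smooth on $X^\sharp$.

\begin{prop}\label{prop:worm}
Let $a<2n$. For small $\eps$, there is an ACH Einstein metric $g^\sharp$ on $X^\sharp$ with $g^\sharp-g=O((\eps/\rho)^a)$ on $X_\eps$, uniformly in $\eps$.
\end{prop}
\begin{proof}
Use the weight $w+w'$, which is comparable to $w$ on $X_\eps$. We may assume $a>1$; take $\delta$ so small that $b=a+\delta<2n$. For $\rho\leq1$, both $\ghyp+\kappa$ and $\ghyp+\kappa'$ are Einstein. Hence $E(g+\kappa')=O((ww')^b)$ there. For $1\leq\rho\leq2$ the error is $O(\eps^bw^b)$. So its norm in $C_\delta$ is $O(\eps^a)$.

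Fix a nonnegative $\chi_0\in C_c^\infty(X)$ which is nonzero on each component. The operator
$$(k,\nu)\longmapsto E'k+\tfrac12L_{g+\kappa'}\nu,\qquad k\in\cV_0,\quad\nu\in C_\delta,\quad\nu\perp\chi_0K,$$
has index $0$. It is uniformly invertible, by the argument of \cite[Proposition 4.3.2]{BR}, which we recall. Take a sequence of unit vectors whose images tend to $0$. Its limit on $X$ vanishes, by the choice of $\cV_0$. By Schauder estimates, $w^{-\delta}|\nu|$ is bounded below at points which leave every compact subset of $X$. Rescaling at these points gives a nonzero solution of $L\nu=0$ on $\CH^n$, bounded by the $\delta$-th power of one horospherical weight or of a sum of two. This is excluded by \cite[Lemma 4.2.2 and Theorem 4.3.1]{BR}.

The implicit function theorem, applied to $\Psi$ with $g_k+\kappa'$ in place of $g_k$, now gives a zero of size $O(\eps^a)$. Finally $\kappa'=O((\eps/\rho)^a)$.
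\end{proof}

Lemma~\ref{lem:gap} applies to these metrics. When $K=0$, Lemma~\ref{lem:std} and the proposition give back the theorem of \cite{BR}, that is, Theorem~\ref{theo:glue} for $m=1$.

\section{Obstruction}\label{sec:obs}
\subsection{Unique continuation}
\begin{prop}\label{prop:uc}
If $h\in K$ and $h-\delta^*\alpha=O(w^\infty)$ for some $\alpha\in C_{2n-}$, then $h=0$.
\end{prop}
The first step below is the Carleman method of \cite{Maz,Biq08,BH}. The analytic continuation in the second step is used in \cite{And} when $\pi_1(\Xbar,Y)=0$. The third step removes this condition. It is related to the connectedness theorems of \cite{ChS} for static metrics and of \cite{LW}.

\begin{proof}
\emph{Step 1: near infinity, $h$ is a Lie derivative.} Let $t$ be the distance from $\{u\geq u_1\}$, with $u_1$ small. Put $N=\nabla t$ and $S=\nabla^2t$. The level $\{u=u_1\}$ is strictly convex, and the curvature is negatively pinched beyond it. By the Riccati equation, $S$ is bounded and $S\geq c>0$ on $N^\perp$. Its derivatives are bounded too, by induction: the differentiated equation is a transport equation, damped by $S$ in each tangential slot.

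Integrating transport equations from infinity, we change $\alpha$ by $O(w^\infty)$ so that $(h-\delta^*\alpha)(N,\cdot)=0$. Let $k$ be $h-\delta^*\alpha$ cut off in $\{0\leq t\leq1\}$. Then $F=E'k$ is supported in that region. Let $\|\cdot\|_j$ denote the $H^j$ norm with weight $e^{st}$, for large $s$. We claim that
\begin{equation}\label{eq:carleman}
s^{3/2}\|k\|_0+s^{-1/2}\|k\|_2\leq C\|\nabla^*\nabla k\|_0 .
\end{equation}
Put $f=e^{st}k$. Then $e^{st}\nabla^*\nabla k=D_1f+D_2f$, with $D_1=\nabla^*\nabla-s^2$ and $D_2=s(2\nabla_N+\tr S)$. In unweighted norms,
\begin{gather*}
2\ip{D_1f,D_2f}\geq4s\int S(\nabla f,\nabla f)-Cs\|f\|\|\nabla f\|,\\
\|D_2f\|^2\geq2s^2\|\nabla_Nf\|^2-Cs^2\|f\|^2,\qquad s^3\|f\|^2=s\|\nabla f\|^2-s\ip{D_1f,f}.
\end{gather*}
So $\|D_1f+D_2f\|^2$ controls $\|D_1f\|^2+s\|\nabla f\|^2+s^3\|f\|^2$. The elliptic estimate then gives \eqref{eq:carleman}.

Put $\beta=Bk$ and $\beta_0=\beta(N)=\ip{S,k}+\frac12N\tr k$. The linearized Riccati equation and \eqref{eq:ident} give
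$$N\beta_0=\ip{\nabla_NS,k}-F(N,N),\qquad\nabla_N\beta=S\beta-d\beta_0+(Lk-2F)(N,\cdot).$$
Here $(Lk)(N,\cdot)$ is of first order in $k$, because $k(N,\cdot)=0$. The transport estimate $s\|\cdot\|_j\leq C\|\nabla_N\cdot\|_j$ yields $s\|\beta\|_1\leq C(\|k\|_2+\|F\|_2)$. Since $Lk=2F+2\delta^*\beta$, inequality \eqref{eq:carleman} implies $\|k\|_0\leq C\|F\|_2$. Letting $s\to\infty$, we get $k=0$ for $t>1$.

\emph{Step 2: continuation.} We may assume $X$ connected. Both $g$ and $h$ are analytic. The equation $\delta^*\alpha=h$ is a linear differential equation for $(\alpha,d\alpha)$ along any curve, so $\alpha$ continues analytically along all paths. Let $\tilde X$ be the universal cover, with group $\Gamma$. Call \emph{ends} the components $U_i$ of the preimage of a small collar. Each end gives a global solution $\alpha_i$ on $\tilde X$. If these coincide, they descend to $X$, and $\|h\|^2=-\ip{\dv h,\alpha}=0$.

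Assume then that $h\neq0$, so that some $\alpha_i-\alpha_j$ is a nonzero Killing field. Since $K\neq0$, the compact set where some sectional curvature is nonnegative is not empty. Let $d$ be the distance to this set. On every cover it is invariant under all isometries, and $d+\log u$ is bounded near infinity. It follows that $\Gamma$ is cocompact in $\mathrm{Isom}(\tilde X)$. Hence $\Gamma_0=\Gamma\cap G$ is cocompact in the identity component $G$.

The group $G$ is connected and preserves $d$, so $\Gamma_0$ preserves each end and each $\alpha_i$. Thus the normal cover $\hat X=\tilde X/\Gamma_0$ has at least two ends and a nonzero Killing field. The identity component $H$ of its isometry group has bounded orbits, since its elements lift to $G$. So $H$ is compact and nontrivial.

\emph{Step 3: this is impossible.} Let $T\subset H$ be a maximal torus, of dimension $r$. Put $V=|Z_1\wedge\dots\wedge Z_r|^{1/r}$, for an integral basis of its Lie algebra. Maximal tori are conjugate in $H$. So the normalizer of $T$ in $\mathrm{Isom}(\hat X)$, which preserves $V$, acts cocompactly on each set $\{d\leq R\}$. Killing fields are Jacobi fields along geodesics, and the curvature lies in $[-1-o(1),0]$ near infinity. Hence $V\leq Ce^{5d/4}$.

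The function $u^{3/2}$ is superharmonic near infinity. With this barrier we obtain a harmonic function $\phi$ which is $1+O(e^{-3d/2})$ on one end and $O(e^{-3d/2})$ on the others. By averaging, make it $T$-invariant. Then $f=V|d\phi|$ is not identically zero, and $f\leq Ce^{-d/4}$. Translating $\phi$ by the normalizer and passing to a limit, we may assume that $f$ attains a positive maximum.

Put $\Delta=\tr\nabla^2$ and $\nu=\nabla\phi/|\nabla\phi|$. At a point where $f>0$, choose a real basis $Z_a$ of the Lie algebra which is orthonormal at that point. The vectors $\nabla_{Z_a}Z_b$ are normal to the orbit and $\nabla Z_a$ is skew, so Bochner's formulas give
\begin{align*}
\Delta\log V&=\frac{n+1}2+\frac1r\Big(\sum|\nabla Z_a|^2-2\sum|\nabla_{Z_a}Z_b|^2\Big)\geq\frac{n+1}2,\\
\Delta\log|d\phi|&=-\frac{n+1}2+\frac{|\nabla^2\phi|_{\nu^\perp}^2}{|d\phi|^2}-(\nu\log|d\phi|)^2 .
\end{align*}
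The trace of $\nabla^2\phi/|d\phi|$ along the orbit is $r\,\nu\log V$. So the middle term of the second line is at least $(\nu\log V)^2$. Adding the two lines,
$$\Delta\log f\geq(\nu\log V-\nu\log|d\phi|)\,\nu\log f .$$
By the strong maximum principle $f$ is constant, which contradicts its decay.
\end{proof}

\subsection{Integrable obstructions}
We use the following fact \cite[Lemma 20.8]{AS}. \emph{Let $q:\RR^N\to\RR^d$ be a quadratic map such that $\lambda\circ q$ has index at least $d$ for every nonzero linear form $\lambda$. Then $q$ has a zero at which $dq$ is onto.}

\begin{prop}\label{prop:regular}
Every ACH Einstein metric is a $C^\infty_{\rm loc}$ limit of regular ones, with the same contact structure and with obstruction spaces of no larger dimension.
\end{prop}
\begin{proof}
Work in the gauge (F3). Let $0\neq h\in K_1$. We first show that $q_h$ is positive definite on subspaces of $\cN$ of arbitrarily large dimension.

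The indicial operator of $\alpha\mapsto(\delta^*\alpha)(u\partial_u,\cdot)$ is diagonal, with roots $0,-1,-2$. So we can choose a polyhomogeneous $\alpha=O(w^{2n+\delta})$ such that $\tilde h=h-\delta^*\alpha$ satisfies $\tilde h(\partial_u,\cdot)=O(w^\infty)$. We have $q_h=q_{\tilde h}$ on $\cN$. By Proposition~\ref{prop:uc}, the expansion of $\tilde h$ has a leading term, of order $\sigma>2n$. Frozen at any point of $Y$, this term solves the equation on $\CH^n$. By Lemma~\ref{lem:modes}, $\sigma\leq2n+2$ and $\tilde h=O(w^\sigma)$. Choose $p\in Y$ where the leading term $h_0$ is nonzero, and Darboux coordinates in which $J$ is standard at $p$.

Fix $a\in(2n-\delta,2n)$, so that $a<\sigma<2a$. Let $[f](x)$ be the $C^3$ norm of $f$ on the unit ball about $x$, and put
$$\|f\|_\eps=\sup\,(w/\eps)^{-\delta}[f]+\int(w/\eps)^a[f].$$
The generalized inverse $G$ of $L$ is symmetric. By (F1) and local elliptic estimates, it is bounded on $w^\delta L^\infty$ and $w^aL^\infty$, hence on $w^{-a}L^1$ by duality. So $G$ is bounded for $\|\cdot\|_\eps$, uniformly in $\eps$. Moreover $[f]\leq C\|f\|_\eps(w/\eps)^b$ for $-a\leq b\leq\delta$. Taking $b=a-\sigma$, we find
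\begin{equation}\label{eq:interp}
\int(w/\eps)^\sigma[f]^2\leq C\|f\|_\eps^2 .
\end{equation}

Let $k$ be a test solution. Cut it off at $\rho\sim R$, dilate it by $\eps$ into the chart, and project its boundary value onto $\cS$. This gives $k_\eps\in\cV$. For fixed $R$, the rescaled CR structures converge smoothly and the rescaled remainders tend to $0$ in $C_\delta$. So if $R\to\infty$ slowly as $\eps\to0$,
$$\|E'k_\eps\|_\eps\to0,\qquad\eps^{-\sigma}\int\ip{E''(k_\eps,k_\eps),\tilde h^\dagger}\to q_{h_0}(k).$$
There is $k'\in\cV_0$ of size $o(\eps^a)$ such that $f=E'(k_\eps+k')\perp K$, and $\|f\|_\eps\to0$. By \eqref{eq:ident}, $PBGf=0$, so $BGf=0$. Therefore $k_\eps+k'-2Gf\in\cN$. By \eqref{eq:interp} and $2a>\sigma$, the two corrections do not change the limit. Thus $\eps^{-\sigma}q_h$ converges to $q_{h_0}$ on any finite dimensional space of test solutions, and Proposition~\ref{prop:indef} proves the claim.

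By compactness of the unit sphere of $K_1$, there is a finite dimensional $\cN_0\subset\cN$ on which $q:\cN_0\to K_1^*$ satisfies the hypothesis of the fact quoted above. For small $k\in\cN_0\oplus\cV_0$, solve $\Psi(k,\nu)=o(k)\in K$ with $\nu\perp K$. The differential of the map $o$ vanishes on $\cN_0$, and sends $\cV_0$ onto the orthogonal complement of $K_1$ in $K$. For $k\in\cN_0$, its second derivative is $E''(k,k)$ plus terms $E'k''+\delta^*\alpha$ with $k''$ and $\alpha$ bounded. So its $K_1$ component is $q(k)$.

As $s\to0$, the maps $(k,k')\mapsto s^{-2}o(sk+s^2k')$ converge locally in $C^1$ to $\frac12d^2o(k,k)+do(k')$. The limit has a zero where its differential is onto. Hence $\Psi$ has arbitrarily small zeros where $d\Psi$ is onto. By Section~\ref{sec:def} they are regular Einstein metrics, and Lemma~\ref{lem:gap} bounds their obstruction spaces.
\end{proof}

\subsection{Wormholes remove the obstruction}
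Call a $1$-handle \emph{trivial} if its feet lie in one Darboux ball and have the same coorientation there.

\begin{prop}\label{prop:kill}
Let $g$ be ACH Einstein, $Z\subset X$ compact, and $\mathcal U$ an open $C^\infty$ neighborhood of $g|_Z$. After attaching finitely many trivial $1$-handles, there is an unobstructed ACH Einstein metric whose restriction to $Z$ lies in $\mathcal U$.
\end{prop}
\begin{proof}
Among all ACH Einstein metrics on such manifolds with restriction in $\mathcal U$, choose one for which $\dim K$ is minimal. Call it $(X,g)$ again. By Proposition~\ref{prop:regular} we may assume that it is regular. Suppose that $K\neq0$. By minimality and Lemma~\ref{lem:gap}, each family of Einstein metrics below has the same $\dim K$, and satisfies \eqref{eq:gap}.

\emph{Step 1: a spherical region on which $\tau_h\neq0$.} Choose $h\in K$ and $p\in Y$ with $\tau_h(p)\neq0$. Apply Lemma~\ref{lem:std} at $p$, with $g_*=\ghyp$. Fix $a\in(2n-\delta,2n)$. The operators $L_{g^r}$ and $L_g$ are $O(r^\delta)$ close on $C_a$, and their kernels have the same dimension. So there are obstructions $h^r=h+O(r^\delta w^a)$ for $g^r$.

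On $\CH^n$, choose a variation supported in $\{\rho<1/2\}$ whose boundary value satisfies $\int\ip{A,\tau_h(p)}\neq0$. Let $k_r$ be its dilate by $r$. After rescaling, $r^{-2n}h^r\to w^{2n}\hat\tau_h(p)$ in $C_a$, and $E'_{g^r}k_r$ converges in $C_\delta$. Therefore
$$r^{-2n}\int\ip{E'_{g^r}k_r,h^r}\longrightarrow c_n\int\ip{A,\tau_h(p)}\neq0 .$$
By \eqref{eq:green}, $\tau_{h^r}$ is nonzero somewhere in $\{\rho<r/2\}$. Rename $g^r,h^r$ as $g,h$. We are now in the situation of Proposition~\ref{prop:worm}, at two points $p_0,p_1$ of one Darboux ball where $\tau_h\neq0$. By Lemma~\ref{lem:flux}, after rotating one chart,
$$\mathcal F_0=\mathcal F(\tau_h(p_0),\tau_h(p_1))\neq0 .$$

\emph{Step 2: first order variation of $L$.} Let $L'(k)$ be the derivative of $L$ in the direction $k$. For bounded $k$, integration by parts gives
$$\ell(k):=\int\ip{L'(k)h,h}=\int\ip{k,f},$$
where $f=O(w^{4n})$ is quadratic in $h$. Since $g$ is regular, every $k\in\cN$ is tangent to a curve of Einstein metrics $g_s$. By \eqref{eq:gap}, $\ip{L_{g_s}h,h}=O(s^2)$. So $\ell=0$ on $\cN$.

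The space $\cN$ contains $K$ and all compactly supported $\delta^*\alpha$. Hence $f\perp K$ and $\dv f=0$. Solve $Lh_2=2f$ in $C_\delta$. By \eqref{eq:ident}, $\dv h_2=0$. Every $A$ orthogonal to $\tau_K$ is the boundary value of an element of $\cN$, so \eqref{eq:green} shows that $\tau_{h_2}\in\tau_K$. Subtracting an element of $K$, we get
\begin{equation}\label{eq:h2}
h_2=O(w^{2n+\delta}),\qquad\ell(k)=\int\ip{E'k,h_2}\quad\text{for all bounded }k .
\end{equation}

\emph{Step 3: the wormhole.} Take $a<2n$ close to $2n$. Let $g^\sharp$ be given by Proposition~\ref{prop:worm}, with operator $L^\sharp$, and put $h^\sharp=h+h'$. On $X_\eps$,
$$k:=g^\sharp-g=O((\eps/\rho)^a),\qquad h=O(w^a),\qquad h'=O((\eps w/\rho^2)^a),$$
and
$$L^\sharp h^\sharp=Lh'+L'(k)h+\text{terms of type }k\,k\,h\text{ and }k\,h' .$$
For $\rho\leq1$, the tensor $h'$ is killed by the operator of $\ghyp+\kappa'$, and this metric differs from $g$ by $O(w^a)$. So every term is $O(\eps^a(w/\rho)^a)$. There are $O(|\log\eps|)$ dyadic shells. By \eqref{eq:shell} and \eqref{eq:gap},
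$$\ip{L^\sharp h^\sharp,h^\sharp}_{L^2}=O(\eps^{2a}|\log\eps|).$$
The integrand of this pairing is $\ip{Lh'+L'(k)h,h}+O(\eps^{3a/2}(w/\rho)^{2a})$. Consequently
\begin{equation}\label{eq:final}
\int_{X_\eps}\ip{Lh',h}+\int_{X_\eps}\ip{L'(k)h,h}=o(\eps^{2n}).
\end{equation}

Let $\tilde k$ be $k$ cut off in the shell $\{\sqrt\eps\leq\rho\leq2\sqrt\eps\}$. The second integral is $\ell(\tilde k)+O(\eps^{3a/2})$. Both $g$ and $g+k$ are Einstein, so $E'\tilde k$ is $O(\eps^{a/2})$ on the shell and $O((\eps/\rho)^{2a})$ outside it. By \eqref{eq:shell} and \eqref{eq:h2},
$$\ell(\tilde k)=O(\eps^{(a+2n+\delta)/2})=o(\eps^{2n}).$$

By Green's formula, the first integral in \eqref{eq:final} is the sum of two fluxes through $\{\rho=\sqrt\eps\}$. They are equal, since $I_\eps$ exchanges $h$ and $h'$ and reverses the normal. Dilate by $\eps^{-1/2}$. Then $\eps^{-n}h$ and $\eps^{-n}h'$ converge, with domination by $w^{2n}$, to the two tensors which define $\mathcal F_0$. So the first integral is $\pm2\mathcal F_0\eps^{2n}+o(\eps^{2n})$. This contradicts \eqref{eq:final}.
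\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Proposition~\ref{prop:kill} gives an unobstructed metric on $X$ with some trivial $1$-handles attached. Each of them, in reverse order, is cancelled by a Weinstein $2$-handle along an isotropic circle which meets its belt sphere once \cite[Theorem 12.22]{CE}. This is possible because $n\geq2$. The result is identified with $(\Xbar,\xi)$ by a diffeomorphism which is the identity on the given compact set. By Theorem~\ref{theo:glue} it carries an unobstructed ACH Einstein metric close to $g$ on that set. This proves Corollary~\ref{cor:dense}.

Now attach the prescribed handles one at a time. For index $1$ use Lemma~\ref{lem:std} and Proposition~\ref{prop:worm}, and for higher index use Theorem~\ref{theo:glue}. At each step the metric remains unobstructed, and it changes as little as we wish on the compact set.
\end{proof}

\end{document}
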